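\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tran}{{\rm Tran}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\PP}{\mathbf P}

\begin{document}

\title[Endoscopic transfer and parahoric Hecke algebras]{On endoscopic transfer for central elements in parahoric Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article proves the parahoric case of Haines' $Z$-transfer conjecture: on functions invariant under a parahoric subgroup, endoscopic transfer commutes with the stable Bernstein center. Equivalently, endoscopic transfer respects Satake parameters. We treat standard endoscopy for every connected reductive $p$-adic group, including ramified and non-quasi-split groups, and twisted endoscopy for unramified groups. There is no restriction on $p$.
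\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a finite extension $F$ of $\mathbb Q_p$, and let $\theta$ be an $F$-automorphism of $G$. We work in one of two settings:
\begin{enumerate}
\item[(S)] $\theta=1$, and $G$ is arbitrary;
\item[(T)] $G$ is unramified, and $\theta$ has finite order and preserves an $F$-splitting.
\end{enumerate}
Let $H$ be an endoscopic group for $(G,\theta)$, with $L$-embedding $\eta:{}^LH\to{}^LG$. The {\em stable Bernstein center} $\mathfrak Z^{\rm st}(G)$ is the ring of regular functions on semisimple parameters $W_F\to{}^LG$. Through the correspondence $\pi\mapsto\varphi_\pi$ of Fargues and Scholze \cite{FS}, an element $Z\in\mathfrak Z^{\rm st}(G)$ gives elements $Z_G$ and $Z_H$ of the Bernstein centers of $G(F)$ and $H(F)$:
$$
Z_G(\pi)=Z(\varphi_\pi),\qquad Z_H(\sigma)=Z(\eta\circ\varphi_\sigma).
$$
The {\em $Z$-transfer conjecture} \cite[\S6.2]{Ha14} predicts that the transfer of orbital integrals intertwines $Z_G$ with $Z_H$.

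Let $J\subset G(F)$ be a parahoric subgroup. To each irreducible representation $\pi$ with $\pi^J\ne0$, Haines \cite{Ha15} attached a Satake parameter $s(\pi)$ in the affine variety
$$
\cP(G)=[\widehat G^{I_F}\rtimes\Phi]_{\rm ss}/\widehat G^{I_F},
$$
where $I_F$ is the inertia group and $\Phi$ is a Frobenius element. A regular function $u$ on $\cP(G)$ determines an element $z_u$ of the center $\mathcal Z(G(F),J)$ of the parahoric Hecke algebra, which acts on $\pi^J$ by $u(s(\pi))$. The test functions of Shimura varieties with parahoric level are of this form \cite{HR}, and so is every central element if $G$ is quasi-split. Extended by zero, $u$ is also an element of $\mathfrak Z^{\rm st}(G)$. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(S)} or {\rm(T)}. Let $f\in C_c^\infty(G(F)\theta)$ be left invariant under $J$, and let $f^H\in C_c^\infty(H(F))$ be a transfer of $f$.
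\begin{enumerate}
\item[(A)] For every $Z\in\mathfrak Z^{\rm st}(G)$, the function $Z_H*f^H$ is a transfer of $Z_G*f$.
\item[(B)] For every regular function $u$ on $\cP(G)$, the function $u_H*f^H$ is a transfer of $z_u*f$.
\item[(C)] Suppose $G$ and $\eta$ are unramified, and let $J_H\subset H(F)$ be an Iwahori subgroup. Then $f^H$ can be chosen bi-invariant under $J_H$. For this choice, $b(z)*f^H$ is a transfer of $z*f$ for all $z\in\mathcal Z(G(F),J)$, where
$$
b:\mathcal Z(G(F),J)\to\mathcal Z(H(F),J_H)
$$
is the homomorphism dual to $\eta:\cP(H)\to\cP(G)$.
\end{enumerate}
\end{theorem}

When $f$ is the characteristic function of $J\theta$, parts (B) and (C) express the transfer of a central element in terms of the transfer of the unit. This is the fundamental lemma for centers of parahoric Hecke algebras. We deduce the theorem from a statement about the dual map $\Tran$ on stable characters.

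\begin{theorem}\label{spectral}
Assume {\rm(S)} or {\rm(T)}. Let $\Theta$ be a stable virtual character of $H(F)$, all of whose constituents have Fargues--Scholze parameter $\varphi$. Let $\pi$ be a constituent of $\Tran\,\Theta$ with $\pi^J\neq0$. Then $\eta\circ\varphi$ is unramified, and its class in $\cP(G)$ is $s(\pi)$.
\end{theorem}

The construction of $s(\pi)$ in \cite{Ha15} passes from $\pi$ to a character of a minimal Levi subgroup $M$, and from there to the quasi-split inner form $M^*$, matching the trivial representation of $M$ with the Steinberg representation of $M^*$. Our analysis of $\Tran\,\Theta$ also descends to Levi subgroups. Collect the parahoric-spherical constituents with the wrong parameter into a virtual character $X$. By induction on Levi subgroups, all proper Jacquet modules of $X$ vanish. It follows that the constituents of $X$ and their Aubert duals are both tempered, so that $X$ comes from a unitary principal series with an elliptic $R$-group element. Such principal series exist only for inner forms of type $A$ and for two unitary groups of rank one, and for these groups the character identities are known. The induction is possible because, by a recent theorem of Hansen \cite{Han}, stable characters can be separated according to their parameters.

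We now describe what was known before. For $G$ unramified and $J$ hyperspecial, the theorem follows from the fundamental lemma for spherical Hecke algebras. The passage from the unit to the whole algebra is due there to Clozel \cite{Cl} and Labesse \cite{La90} for base change, to Hales \cite{Hal} for standard endoscopy, and to Lemaire, M{\oe}glin and Waldspurger \cite{LMW,LW} for twisted endoscopy. For other parahoric subgroups, Haines \cite{Ha09} treated stable base change for unramified groups. His result has been extended to other principal series blocks \cite{Ha12,LiS} and to function fields \cite{BI,Ji}, always for stable base change and unramified groups. When $H$ is the quasi-split inner form of $G$, the conjecture was proved by Cohen \cite{Co} for inner forms of ${\rm GL}_n$, and by Hansen \cite[Thm.~1.4]{Han} for extended pure inner forms. It also holds whenever one has a local Langlands correspondence which satisfies the endoscopic character identities and agrees with that of \cite{FS}; for such comparisons see \cite{HKW,DHKZ}. To our knowledge, for proper endoscopic groups Theorem \ref{main} is new even when $G$ is split of type $E_8$.

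Setting (T) includes $G={\rm Res}_{E/F}G_0$, with $G_0$ and $E/F$ unramified and $\theta$ a generator of ${\rm Gal}(E/F)$. In that case (C) is a parahoric counterpart of the twisted fundamental lemma which Kottwitz \cite{Ko90} uses to stabilize the point count for Shimura varieties.

We do not prove the $Z$-transfer conjecture for arbitrary $f$, and we do not treat $\theta\ne1$ unless $G$ is unramified; see Remark \ref{limits}. The endoscopic classification for unitary groups is used only for ${\rm U}_3$ and ${\rm U}_4$, and only if some Levi subgroup of $G$ has a factor of type (b) or (c) in Proposition \ref{list}.

\medskip

The article is organized as follows. After fixing notation in \S\ref{notation}, we relate $\cP(G)$ to the stable center in \S\ref{param}, and state in \S\ref{review} the results on transfer that we use. The induction is carried out in \S\S\ref{cusp}, \ref{reduction}. It gives Theorem \ref{spectral} in setting (T) in \S\ref{unram}. For setting (S), we determine the groups at which the induction stops in \S\ref{classif}, show how to change the center in \S\ref{change}, and conclude in \S\ref{general}. Theorem \ref{main} is proved in \S\ref{final}.

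\section{Notation and conventions}\label{notation}

We fix a minimal parabolic subgroup of $G$ with Levi factor $M$, and write $W$ for the relative Weyl group. In setting (T) these come from the $\theta$-stable splitting. For a standard Levi subgroup $L$, we write $i_L$ and $r_L$ for normalized induction and the normalized Jacquet functor, and $\iota_L:{}^LL\to{}^LG$ for the inclusion. Let $G_{\rm sc}$ be the simply connected cover of $G_{\rm der}$, let $M_{\rm sc}\subset G_{\rm sc}$ be the inverse image of $M$, and let $M_{\rm sc}(F)^1$ be the maximal compact subgroup of $M_{\rm sc}(F)$.

Langlands' homomorphism $H^1(W_F,Z(\widehat G))\to{\rm Hom}(G(F),\mathbb C^\times)$ is injective, and $\omega$ always denotes a character in its image. We have $\omega=1$ except in \S\S\ref{change}, \ref{general}, where $\theta=1$.

An {\em endoscopic datum} for $(G,\theta,\omega)$ is a triple $(H,s,\eta)$. Here $H$ is quasi-split, $s\hat\theta$ is a semisimple element of $\widehat G\hat\theta$, and $\eta:{}^LH\to{}^LG$ is an $L$-embedding which identifies $\widehat H$ with the connected centralizer of $s\hat\theta$. We require
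\begin{equation}\label{datum}
{\rm Int}(s)\circ{}^L\theta\circ\eta=a\cdot\eta
\end{equation}
for a cocycle $a$ representing $\omega$. The datum need not be elliptic. As in \cite{Ha14}, we consider only data that come with an $L$-embedding; in setting (S) one reduces to these by a $z$-extension of $G$.

Transfer factors are those of \cite{LS,KS}, and their normalization by a scalar plays no role. We take the version \cite{KS12} that matches the Langlands correspondence for tori. Thus, if $\eta$ is multiplied by a cocycle in $Z(\widehat H)$, then $\Tran$ is composed with the twist by the corresponding character of $H(F)$. The element $\Phi$ corresponds to a uniformizer under the reciprocity map.

If $\pi$ is irreducible and $\pi\circ\theta\cong\pi\otimes\omega$, then $\pi$ has a twisted character on $G(F)\theta$, well defined up to a scalar. These characters are linearly independent, and we call their finite linear combinations {\em virtual characters}. The {\em constituents} of a virtual character are the $\pi$ with nonzero coefficient. We write $R(H)$ for the space of ordinary virtual characters of $H(F)$, and $SR(H)$ for the subspace of stable ones.

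In setting (T), let $\cS(G)$ be the set of irreducible representations with nonzero Iwahori-fixed vectors. In setting (S), let $\cS(G)$ be the larger set of irreducible representations whose pull-back to $G_{\rm sc}(F)$ has such vectors. By the theorem of Borel and Casselman, $\cS(G)$ consists of the irreducible subquotients of the representations $i_M(\chi)$, where $\chi$ is unramified in setting (T), and is trivial on the image of $M_{\rm sc}(F)^1$ in setting (S). This image contains the commutators of $M(F)$, so $\chi$ is a character. In both settings we have:
\begin{equation}\label{hered}
\text{if $\sigma$ is irreducible and $i_L(\sigma)$ has a subquotient in $\cS(G)$, then $\sigma\in\cS(L)$.}
\end{equation}

\section{The parameter space}\label{param}

By a {\em parameter} we mean a semisimple $L$-homomorphism $W_F\to{}^LG$, up to $\widehat G$-conjugacy. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ and use the following properties of $\pi\mapsto\varphi_\pi$.
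\begin{enumerate}
\item[(F1)] It is the usual correspondence for tori. It is compatible with character twists, products, Weil restriction, and pull-back along homomorphisms inducing an isomorphism of adjoint groups. If $\pi$ is a subquotient of $i_L(\sigma)$, then $\varphi_\pi=\iota_L\varphi_\sigma$ \cite[Thm.~I.9.6]{FS}.
\item[(F2)] It is the semisimplification of the usual correspondence for inner forms of ${\rm GL}_n$ \cite{HKW} and for unitary groups \cite[\S1.3]{DHKZ}.
\item[(F3)] Convolution with an excursion operator preserves the space of functions whose stable orbital integrals vanish \cite[Thm.~1.1]{Han}.
\end{enumerate}

Let $SR(H)_\varphi$ be the space of stable virtual characters all of whose constituents have parameter $\varphi$.

\begin{lemma}\label{separate}
We have $SR(H)=\bigoplus_\varphi SR(H)_\varphi$.
\end{lemma}

\begin{proof}
Write $\Theta\in SR(H)$ as a finite sum $\sum\Theta_\varphi$, grouping constituents by their parameters. If $Z$ is an excursion operator, then $f\mapsto\Theta(Z*f)=\sum Z(\varphi)\Theta_\varphi(f)$ is stable by (F3). Excursion operators separate parameters, so each $\Theta_\varphi$ is stable.
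\end{proof}

Let $v:W_F\to\mathbb Z$ be the homomorphism with kernel $I_F$ and $v(\Phi)=1$. A function $Z$ on parameters is {\em regular} if, for every $\varphi$ and every torus $S\subset\widehat G$ centralizing the image of $\varphi$, the function $t\mapsto Z(t^v\varphi)$ is regular on $S$. These functions form the ring $\mathfrak Z^{\rm st}(G)$; compare \cite[\S5]{Ha14}. For a Levi subgroup $L$ of $G$ or $H$, the torus $(Z(\widehat L)^{W_F})^\circ$ maps onto the unramified characters of $L(F)$. So (F1) shows that $Z_G$ and $Z_H$ are regular on the Bernstein varieties, and hence lie in the Bernstein centers.

A parameter is {\em unramified} if it has a representative with $\varphi(w)=1\rtimes w$ for $w\in I_F$. The map $\varphi\mapsto\varphi(\Phi)$ identifies the set of unramified parameters with $\cP(G)$. By \cite[\S5]{Ha15}, this is the affine variety $(\widehat T^{I_F})_\Phi/\widehat W^{W_F}$, where $\widehat T$ is the torus of the Galois-stable splitting of $\widehat G$ and $\widehat W$ is its Weyl group. Its regular functions are the invariant regular functions on $\widehat G^{I_F}\rtimes\Phi$. Since $t^v\varphi$ and $\varphi$ agree on $I_F$, extension by zero embeds them in $\mathfrak Z^{\rm st}(G)$.

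If $\pi^J\neq0$, then $\pi$ is a subquotient of $i_M(\chi)$ for a weakly unramified character $\chi\in(Z(\widehat M)^{I_F})_\Phi$. Its Satake parameter is \cite[\S\S9, 11]{Ha15}
\begin{equation}\label{satake}
s(\pi)=\delta_{B_{M^*}}^{-1/2}\,\chi\rtimes\Phi,
\end{equation}
where $B_{M^*}$ is a Borel subgroup of $M^*$ and its modulus character is viewed in $\widehat T^{I_F}$. The next lemma is due to Q.~Li \cite{LiQ}; we recall the argument.

\begin{lemma}\label{FSsatake}
If $\pi^J\ne0$, then $\varphi_\pi$ is unramified and its class in $\cP(G)$ is $s(\pi)$.
\end{lemma}

\begin{proof}
By (F1) and (\ref{satake}) we may assume $G=M$ and $\pi=1$, and then that $M$ is adjoint. Now $M$ is a product of Weil restrictions of groups ${\rm PGL}_1(D)$, and (F1) reduces us to $D^\times$. By (F2), the trivial representation of $D^\times$ has the semisimple parameter of the Steinberg representation of the split form. This is (\ref{satake}).
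\end{proof}

\begin{Remark}
We do not use the assertion of \cite[Lemma 8.2]{Ha15} that $s(\pi)$ determines the $W$-orbit of $\chi$, which can fail. For the non-split ${\rm SO}_5$ we have $Z(\widehat M)=\mathbb C^\times\times\{\pm1\}$. If $q$ is the order of the residue field, then $(-q^{1/2},1)$ and $(q^{1/2},-1)$ give the same class in ${\rm Sp}_4(\mathbb C)$. This is why Theorem \ref{main}(B) is stated for the elements $z_u$.
\end{Remark}

\section{Review of spectral transfer}\label{review}

An {\em elliptic triple} $\tau=(L,\sigma,r)$ consists of a Levi subgroup $L$, a unitary discrete series representation $\sigma$ of $L(F)$, and a regular element $r$ of the (twisted) $R$-group of $\sigma$. It gives a virtual character $\Theta_\tau$, whose constituents occur in $i_L(\sigma)$; see \cite{Ar93,Wa18}. Let $\cE(G\theta)$ be the span of the twists $\Theta_\tau\otimes\nu$ by $\theta$-invariant characters $\nu:G(F)\to\mathbb R_{>0}$. Taken up to conjugacy and scalars, the nonzero $\Theta_\tau\otimes\nu$ form a basis. All constituents of one basis element have the same supercuspidal support, so $\cE(G\theta)$ is graded by supercuspidal supports.

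For a Levi subgroup $L'$ of $H$, put $S\cE(L')=\cE(L')\cap SR(L')$ and $W(L')=N_{H(F)}(L')/L'(F)$. Then
\begin{equation}\label{decomp}
R(H)=\bigoplus_{L'}i_{L'}\big(\cE(L')^{W(L')}\big),\qquad
SR(H)=\bigoplus_{L'}i_{L'}\big(S\cE(L')^{W(L')}\big),
\end{equation}
where $L'$ runs over conjugacy classes, and $i_{L'}$ is injective on $\cE(L')^{W(L')}$. The first equality follows from \cite{Ar93} and the Langlands classification. For the second, suppose $\sum i_{L'}\Theta_{L'}$ is stable, and take $L'$ maximal with $\Theta_{L'}\ne0$. Only this term contributes on the elliptic elements of $L'$, so $\Theta_{L'}$ is stable there. By \cite[Thm.~6.1]{Ar96} it is stable everywhere. We subtract $i_{L'}\Theta_{L'}$ and repeat.

Every $f\in C_c^\infty(G(F)\theta)$ has a transfer $f^H$, by the work of Ng\^o and Waldspurger. For $\Theta\in SR(H)$ we put $(\Tran\,\Theta)(f)=\Theta(f^H)$. We use the following results.

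\begin{enumerate}
\item[(E1)] {\em Density} \cite[\S6]{Ar96}, \cite[Ch.~XI]{MW}. A function on $H(F)$ which is annihilated by $SR(H)$ has vanishing stable orbital integrals.

\item[(E2)] {\em Elliptic characters} \cite[Thm.~6.2]{Ar96}, \cite[Ch.~XI]{MW}. If the datum is elliptic, then $\Tran$ maps $S\cE(H)$ into $\cE(G\theta)$.

\item[(E3)] {\em Induction} \cite[Ch.~I, \S\S3--4]{MW}. Let $L'$ be a Levi subgroup of $H$, and suppose $\Tran\circ i_{L'}\ne0$ on $SR(L')$. Then $L'$ belongs to an elliptic datum $(L',s',\eta')$ for a $\theta$-stable standard Levi subgroup $L$ of $G$, such that $\iota_L\eta'$ is $\widehat G$-conjugate to $\eta\iota_{L'}$. Up to a scalar,
$$
\Tran\circ i_{L'}=i_L\circ\Tran_{L'}^L.
$$

\item[(E4)] {\em Jacquet modules} (\cite[Thm.~5.6]{Hi} in setting (S), \cite[App.~C]{Xu} in setting (T)). Jacquet functors preserve stability. Let $L$ be a $\theta$-stable standard Levi subgroup of $G$. There are finitely many parabolic subgroups of $H$, whose Levi factors $L_j$ belong to data $(L_j,s_j,\eta_j)$ for $(L,\theta)$, and scalars $c_j$, such that $\iota_L\eta_j$ is $\widehat G$-conjugate to $\eta\iota_{L_j}$ and
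$$
r_L\circ\Tran=\sum_j c_j\,\Tran_{L_j}^L\circ r_{L_j}.
$$
\end{enumerate}
The references state (E2) for tempered characters, and the form above follows by twisting. By (\ref{decomp}), (E2) and (E3), which hold for any $\omega$, the distribution $\Tran\,\Theta$ is a virtual character.

\begin{defn}
We say that $\PP(G,\omega)$ holds if, for every datum $(H,s,\eta)$ for $(G,\theta,\omega)$, every $\varphi$, and every $\Theta\in SR(H)_\varphi$, each constituent $\pi\in\cS(G)$ of $\Tran\,\Theta$ satisfies $\varphi_\pi=\eta\varphi$. We write $\PP(G)$ for $\PP(G,1)$.
\end{defn}

By Lemma \ref{FSsatake}, Theorem \ref{spectral} follows from $\PP(G)$.

\section{Virtual characters without Jacquet modules}\label{cusp}

A virtual character in the principal series is not always determined by its Jacquet modules, as the reducible unitary principal series of ${\rm SL}_2$ shows. The next lemma says that every elliptic example is of this kind. It is related to the theorem of Evens and Mirkovi\'c \cite{EM} that modules over graded Hecke algebras are determined by their weights.

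\begin{lemma}\label{cusplemma}
Let $X\in\cE(G\theta)$ have all its constituents in $\cS(G)$. Suppose that $r_LX=0$ for every $\theta$-stable standard Levi subgroup $L\ne G$. Then $X$ is a linear combination of characters $\Theta_\tau\otimes\nu$ with $\tau$ of the form $(M,\chi,r)$.
\end{lemma}

\begin{proof}
Let $\pi$ be a constituent of $X$. Its supercuspidal support lies on $M$, so by \cite{Au} there is an exact sequence
$$
0\to\pi\to\bigoplus_{{\rm corank}\,L=1}i_Lr_L\pi\to\bigoplus_{{\rm corank}\,L=2}i_Lr_L\pi\to\cdots\to i_Mr_M\pi\to\hat\pi\to0,
$$
the sums running over standard Levi subgroups. The map $\pi\mapsto\hat\pi$ is an involution on irreducible representations. In the Grothendieck group we have $r_M\hat\pi=w_0\cdot r_M\pi$, where $w_0$ is the longest element of $W$.

An isomorphism $\pi\circ\theta\cong\pi$ extends, with suitable signs, to the whole sequence, where it permutes the summands according to the action of $\theta$ on Levi subgroups. Only the $\theta$-stable $L$ contribute to the twisted trace. Hence the twisted character of $\hat\pi$ is obtained from that of $\pi$ by applying an operator
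$$
\sum_{\theta(L)=L}\pm\, i_Lr_L,
$$
with signs independent of $\pi$. By hypothesis this operator sends $X$ to $\pm X$. So $\hat\pi$ is again a constituent of $X$, and both $\pi$ and $\hat\pi$ are essentially tempered.

Let $\chi$ be a character occurring in $r_M\pi$, and let $\lambda$ be the projection of its real part to the span of the relative roots. By Casselman's criterion \cite[III.2.2]{Wa03}, applied to $\pi$ and $\hat\pi$, both $\lambda$ and $w_0\lambda$ are nonnegative combinations of simple roots. Since $w_0$ takes this cone to its negative, $\lambda=0$.

Now suppose that $\Theta_\tau\otimes\nu$ occurs in $X$, with $\tau=(L,\sigma,r)$. The representations $i_L(\sigma)\otimes\nu$ attached to non-conjugate $(L,\sigma,\nu)$ are disjoint, so $X$ has a constituent in $i_L(\sigma)\otimes\nu$. By the preceding paragraph, the supercuspidal support of $\sigma$ is a unitary character of $M(F)$. Casselman's criterion for square integrability \cite[III.1.1]{Wa03} then forces $L=M$.
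\end{proof}

\section{Reduction to unitary principal series}\label{reduction}

The first step below follows an idea of Arthur, developed in \cite{LMW}. The second plays the part that elementary functions play in \cite{La90}.

\begin{prop}\label{minimal}
Suppose that $\PP(L)$ holds for all $\theta$-stable standard Levi subgroups $L\neq G$, and that $\PP(G)$ fails. Then there are an elliptic datum $(H,s,\eta)$, a character $\Theta\in S\cE(H)\cap SR(H)_\varphi$, and a basis element $\Theta_\tau\otimes\nu$ occurring in $\Tran\,\Theta$, such that
\begin{enumerate}
\item[(i)] $\tau=(M,\chi,r)$, and the constituents of $i_M(\chi)$ lie in $\cS(G)$;
\item[(ii)] the constituents of $i_M(\chi)\otimes\nu$ do not have parameter $\eta\varphi$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a datum and a character $\Theta\in SR(H)_\varphi$ for which $\PP(G)$ fails. Call $\pi$ {\em bad} if $\pi\in\cS(G)$ and $\varphi_\pi\ne\eta\varphi$. This property depends only on the supercuspidal support of $\pi$. We shall use the following observation twice.

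\smallskip
$(*)$ {\em Let $(L',s',\eta')$ be a datum for a $\theta$-stable standard Levi subgroup $L\ne G$, where $L'$ is a Levi subgroup of $H$ and $\iota_L\eta'$ is conjugate to $\eta\iota_{L'}$. Let $\Theta'\in SR(L')_{\varphi'}$ with $\iota_{L'}\varphi'=\varphi$. If $\sigma$ is a constituent of $\Tran_{L'}^L\Theta'$, then $i_L(\sigma)$ has no bad subquotient.}
\smallskip

Indeed, suppose $\pi\in\cS(G)$ is a subquotient of $i_L(\sigma)$. Then $\sigma\in\cS(L)$ by (\ref{hered}), and $\PP(L)$ gives $\varphi_\pi=\iota_L\varphi_\sigma=\iota_L\eta'\varphi'=\eta\varphi$.

\smallskip
\noindent{\bf Step 1: reduction to elliptic characters.} By (\ref{decomp}) and Lemma \ref{separate}, $\Theta$ is a sum of characters $i_{L'}\Theta'$ with $\Theta'\in S\cE(L')\cap SR(L')_{\varphi'}$. The terms with $\iota_{L'}\varphi'\neq\varphi$ add up to zero, and we omit them. The transfer of one of the remaining terms has a bad constituent. Apply (E3) to this term. By $(*)$ we must have $L=G$, so $L'=H$ and the datum is elliptic. We may therefore assume $\Theta\in S\cE(H)$, and then $\Tran\,\Theta\in\cE(G\theta)$ by (E2).

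\smallskip
\noindent{\bf Step 2: the bad part has no Jacquet modules.} Let $X\ne0$ be the sum of the terms of $\Tran\,\Theta$ belonging to bad representations. Since $\cE(G\theta)$ is graded by supercuspidal supports, $X\in\cE(G\theta)$. Let $L\neq G$ be $\theta$-stable and standard. Then $r_LX$ is the sum of the terms of $r_L\Tran\,\Theta$ belonging to those $\sigma$ for which the subquotients of $i_L(\sigma)$ are bad. By (E4),
$$
r_L\Tran\,\Theta=\sum_jc_j\,\Tran^L_{L_j}(r_{L_j}\Theta).
$$
Each $r_{L_j}\Theta$ is stable. By Lemma \ref{separate} and (F1), it is a sum of elements of spaces $SR(L_j)_{\varphi'}$ with $\iota_{L_j}\varphi'=\varphi$. So $(*)$ gives $r_LX=0$.

The proposition now follows from Lemma \ref{cusplemma}.
\end{proof}

\section{Transfer of parameters: unramified case}\label{unram}

In this section we assume (T), so that $M$ is a torus. We call $\eta$ {\em unramified} if $\eta(1\rtimes w)=1\rtimes w$ for $w\in I_F$; then $H$ is unramified. We call a triple $(M,\chi,r)$ {\em unramified} if $\chi$ is.

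The following is proved in \cite{LMW} (see the statements in \S\S1.6--1.8 there), assuming the fundamental lemma for units when the endoscopic group is a torus. That lemma holds for all $p$ by \cite{LW}.
\begin{enumerate}
\item[(E5)] Suppose the datum is elliptic and that an unramified triple occurs in the transfer of an element of $S\cE(H)$. Then $H$ is a torus, and $\eta$ becomes unramified after multiplication by a cocycle in $Z(\widehat H)$. Suppose moreover that $\eta$ is unramified, and let $\xi$ be a character of $H(F)$. If $\xi$ is ramified, no unramified triple occurs in $\Tran\,\xi$. If $\xi$ is unramified, then $\Tran\,\xi$ is a multiple of a single $\Theta_\tau\otimes\nu$, whose constituents lie in the unramified principal series with parameter $\eta\varphi_\xi$.
\end{enumerate}

\begin{theorem}\label{thmT}
In setting {\rm(T)}, the property $\PP(G)$ holds.
\end{theorem}

\begin{proof}
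Every $\theta$-stable standard Levi subgroup is again in setting (T), so we may argue by induction on $\dim G$. If $\PP(G)$ failed, Proposition \ref{minimal} would give an unramified triple occurring in $\Tran\,\Theta$ with parameter different from $\eta\varphi$. By (E5), $H$ is a torus, so $\Theta$ is a multiple of the character with parameter $\varphi$. Twisting $\eta$ and $\Theta$ in opposite ways changes neither $\Tran\,\Theta$ nor $\eta\varphi$, so we may assume $\eta$ is unramified. This contradicts the last two assertions of (E5).
\end{proof}

We need a variant for Theorem \ref{main}(C).

\begin{prop}\label{variant}
Suppose $\eta$ is unramified. If $\Theta\in SR(H)$ has no Iwahori-spherical constituent, then neither has $\Tran\,\Theta$.
\end{prop}

\begin{proof}
We argue by induction as in Proposition \ref{minimal}, now calling every $\pi\in\cS(G)$ bad. The hypothesis on $\Theta$ depends only on supercuspidal supports. It therefore passes to the components of $\Theta$ in (\ref{decomp}) and to the Jacquet modules of $\Theta$. The embeddings $\eta'$ and $\eta_j$ of (E3) and (E4) are unramified, because $1\rtimes I_F$ commutes with $\widehat G$. So the induction hypothesis takes the place of $(*)$.

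If the proposition failed, Steps 1 and 2 would give an elliptic datum and a character $\Theta\in S\cE(H)$, without Iwahori-spherical constituents, such that an unramified triple occurs in $\Tran\,\Theta$. By (E5), $H$ is a torus. Then $\Theta$ is a combination of ramified characters, and this contradicts (E5).
\end{proof}

\section{Elliptic principal series}\label{classif}

In this section and the next two we assume (S). We first find the groups allowed by Proposition \ref{minimal}. For unramified groups the answer is in \cite{Ke,LMW}.

\begin{prop}\label{list}
Suppose $G$ has an elliptic triple $(M,\chi,r)$ with $\chi$ trivial on the image of $M_{\rm sc}(F)^1$. Then every $F$-simple factor of $G_{\rm sc}$ is a Weil restriction of one of the following groups:
\begin{enumerate}
\item[(a)] ${\rm SL}_m(D)$, where $D$ is a central division algebra and $m\geq1$;
\item[(b)] ${\rm SU}_3$, for a ramified quadratic extension;
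\item[(c)] the non-quasi-split ${\rm SU}_4$, for an unramified quadratic extension.
\end{enumerate}
The similitude group ${\rm GU}_4$ of the hermitian space in {\rm(c)} has no such triple.
\end{prop}

\begin{proof}
The affine Weyl group of $G_{\rm sc}$ is $Q^\vee\rtimes W$, where $Q^\vee=M_{\rm sc}(F)/M_{\rm sc}(F)^1$ is the coroot lattice of a reduced root system $\Sigma$. The irreducible components of $\Sigma$ correspond to the isotropic $F$-simple factors. Put $V=Q^\vee\otimes\mathbb R$, and let $P\subset V^*$ be the lattice dual to $Q^\vee$. Choose $x\in V^*$ such that $\chi(\lambda)=e^{2\pi i\langle x,\lambda\rangle}$ for $\lambda\in Q^\vee$.

For $\alpha\in\Sigma$, put $t=\chi(\alpha^\vee)$, and let $q_\alpha,q'_\alpha$ be the Hecke algebra parameters of two adjacent walls parallel to $\ker\alpha$. The rank one Plancherel density is computed in the simply connected cover of the rank one Levi subgroup. By Macdonald's formula \cite[\S3]{Cas} it is a positive multiple of
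$$
\mu_\alpha(\chi)=\left|\frac{1-t^2}{\big(1-(q_\alpha q_\alpha')^{-1/2}t\big)\big(1+(q'_\alpha/q_\alpha)^{1/2}t\big)}\right|^2 .
$$
So $\mu_\alpha(\chi)=0$ exactly when $t=1$, or when $t=-1$ and $q_\alpha\ne q'_\alpha$.

The element $r\in W$ fixes $\chi$, has no nonzero fixed vector in $V^*$, and permutes the positive roots $\alpha$ with $\mu_\alpha(\chi)=0$. It fixes the sum of these roots, so there are none. In particular $\langle x,\alpha^\vee\rangle\notin\mathbb Z$ for all $\alpha$, which means that $x$ lies in an open alcove for $\Sigma^\vee$.

Since $r$ fixes $\chi$, we have $x-rx\in P$. The affine map $g:y\mapsto ry+(x-rx)$ therefore permutes the alcoves, and $x$ is its only fixed point. So $g$ preserves the alcove containing $x$. This alcove is a product of simplices, one for each component of $\Sigma$. In each simplex, the barycenter of any $g$-orbit of vertices is fixed by $g$. Hence $g$ is transitive on the vertices, and $x$ projects to the barycenter of the simplex.

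A connected affine Coxeter diagram with a vertex-transitive automorphism is of type $\widetilde A_{m-1}$ with $m\geq2$, since all the others are trees with at least three vertices. If $m=2$, then $t=-1$ at the barycenter, so we must have $q_\alpha=q'_\alpha$.

We now read the tables of \cite[\S4]{Ti}. An anisotropic factor is a Weil restriction of ${\rm SL}_1(D)$. For $m\geq3$ the only absolutely simple group is ${\rm SL}_m(D)$. In rank one, the two parameters are powers of the order of the residue field. The exponents are $(d,d)$ for ${\rm SL}_2(D)$ with $D$ of degree $d$, $(1,1)$ for (b), and $(3,3)$ for (c). For the other groups of rank one they are $(1,2)$, $(1,3)$, $(1,4)$, $(2,3)$ or $(3,4)$. This proves the first assertion.

For the last assertion, write the hermitian space as $\langle e\rangle\oplus V_0\oplus\langle e'\rangle$, with $V_0$ anisotropic and $e,e'$ a hyperbolic pair. Let $\varpi$ be a uniformizer, and choose a similitude $h$ of $V_0$ with multiplier $\varpi$. Put $m={\rm diag}(1,h,\varpi)\in M(F)$, and let $n$ exchange $e$ and $e'$. Then $nmn^{-1}m^{-1}={\rm diag}(\varpi,1,\varpi^{-1})$ represents $\pm\alpha^\vee$. So $r\chi=\chi$ gives $t=1$, whereas we showed that $t=-1$.
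\end{proof}

\section{Change of group}\label{change}

Proposition \ref{list} restricts $G_{\rm sc}$ but not the center of $G$. We now show that it suffices to treat one group with given adjoint group, provided we allow all $\omega$. This device goes back to \cite{Hal} and \cite{HS}.

Let $p:G_0\to G$ induce an isomorphism of adjoint groups, and let $(H,s,\eta)$ be a datum for $(G,\omega)$. It determines a datum $(H_0,s_0,\eta_0)$ for $(G_0,\omega\circ p)$ and a homomorphism $p_H:H_0\to H$, such that $s_0=\hat p(s)$ and $\eta_0\circ{}^Lp_H={}^Lp\circ\eta$. Up to a scalar, the transfer factor for $G_0$ is the pull-back of the one for $G$. Indeed, $\Delta_I$, $\Delta_{II}$ and $\Delta_{IV}$ involve only the roots and the simply connected cover, and $\Delta_{III}$ is given by pairings which are functorial in the torus. By the Weyl integration formula, $\Tran\,\Theta$ has the value $\sum_\gamma\Delta(\gamma,\delta)\Theta(\gamma)$ at $\delta$, apart from Weyl discriminants. The stable classes related to $\delta\in G_0(F)$ and to $p(\delta)$ correspond bijectively. Hence
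\begin{equation}\label{pullback}
\Tran(p_H^*\Theta)=c\cdot p^*(\Tran\,\Theta)
\end{equation}
for a constant $c\neq0$.

\begin{lemma}\label{products}
The groups $G$ such that $\PP(G,\omega)$ holds for all $\omega$ include the tori, and are closed under products and Weil restriction.
\end{lemma}

\begin{proof}
If $G$ is a torus, then $H=G$, and $\Tran$ is the twist by the character defined by $\eta|_{W_F}$. For a product, the data and transfer factors are products, and $SR(H_1\times H_2)=SR(H_1)\otimes SR(H_2)$. For a Weil restriction, Shapiro's lemma identifies the data, transfer factors and parameters over the two fields. In each case we conclude by (F1).
\end{proof}

\begin{lemma}\label{quotient}
Suppose $p:G_0\to G$ is surjective, with kernel a central torus, and that $p(G_0(F))=\ker\omega$. Then $\PP(G_0)$ implies $\PP(G,\omega)$.
\end{lemma}

\begin{proof}
The group $G(F)/\ker\omega$ is finite and cyclic. If $\pi$ is irreducible and $\pi\cong\pi\otimes\omega$, then its restriction to $\ker\omega$ is a sum of distinct irreducible representations $\pi_i$, each of which induces to $\pi$. The twisted character of $\pi$ restricts to a combination of the characters of the $\pi_i$, with nonzero coefficients. So no cancellation occurs when a virtual character is pulled back to $G_0(F)$.

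Let $\Theta\in SR(H)_\varphi$, and let $\pi\in\cS(G)$ be a constituent of $\Tran\,\Theta$. By (\ref{pullback}), the representation $p^*\pi_i\in\cS(G_0)$ is a constituent of $\Tran(p_H^*\Theta)$. By $\PP(G_0)$ and (F1), the parameters $\varphi_\pi$ and $\eta\varphi$ become conjugate in ${}^LG_0$.

Now $\widehat G\subset\widehat G_0=\widehat G\cdot Z(\widehat G_0)$. It follows that $\varphi_\pi$ is $\widehat G$-conjugate to $a'\cdot\eta\varphi$, where $a'$ is a cocycle in $Z(\widehat G)$ which is a coboundary in $Z(\widehat G_0)$. The character attached to $a'$ is trivial on $p(G_0(F))$, so it equals $\omega^k$ for some $k$. Thus $a'$ is cohomologous to $a^k$. By (\ref{datum}), the element $s^k$ conjugates $\eta\varphi$ to $a^k\cdot\eta\varphi$.
\end{proof}

\begin{lemma}\label{subgroup}
Let $G_0\subset G$ be a connected subgroup containing $G_{\rm der}$. If $\PP(G,\omega)$ holds for all $\omega$, then $\PP(G_0)$ holds.
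\end{lemma}

\begin{proof}
Let $(H_0,s_0,\eta_0)$ be a datum for $G_0$. We first extend it to $G$. The map $\widehat G\to\widehat G_0$ is surjective, with kernel a central torus. Lift $s_0$ to $s\in\widehat G$. The connected centralizer $\widehat H$ of $s$ is the inverse image of $\widehat H_0$. By \cite{La85}, the restriction $\eta_0|_{W_F}$ lifts to an $L$-homomorphism $W_F\to{}^LG$. The lift normalizes $\widehat H$, preserves a splitting of it, and commutes with $s$ up to a cocycle in $Z(\widehat G)$. It therefore defines a datum $(H,s,\eta)$ for $(G,\omega)$, for some $\omega$, which induces the given one. The map $p_H:H_0\to H$ is injective, and its image contains $H_{\rm der}$.

Next we extend $\Theta_0\in SR(H_0)_{\varphi_0}$. Central translations preserve stability, so we may assume that $\Theta_0$ has a central character. Extend this character to $Z(H)(F)$. Then $\Theta_0$ extends to the subgroup $H^+=Z(H)(F)H_0(F)$, which is open, normal, of finite index, and a union of stable classes. Being stable, $\Theta_0$ is invariant under conjugation by $H(F)$. So the character induced to $H(F)$ is a multiple of the extension on $H^+$, and vanishes elsewhere. It is stable.

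Thus $\Theta_0$ is the restriction of some $\Theta\in SR(H)$. Write $\Theta=\sum\Theta_\varphi$ as in Lemma \ref{separate}. By (F1) we may discard the terms with ${}^Lp_H\circ\varphi\ne\varphi_0$.

Let $\pi_0\in\cS(G_0)$ be a constituent of $\Tran\,\Theta_0$. By (\ref{pullback}), it occurs in the restriction of a constituent $\pi$ of some $\Tran\,\Theta_\varphi$. Then $\pi\in\cS(G)$, so $\varphi_\pi=\eta\varphi$, and $\varphi_{\pi_0}={}^Lp\circ\eta\varphi=\eta_0\varphi_0$.
\end{proof}

\begin{prop}\label{model}
Let $G^\flat$ be a group whose derived group is simply connected and whose center is an induced torus. If $\PP(G^\flat,\omega)$ holds for all $\omega$, then $\PP(G)$ holds for every $G$ with $G_{\rm ad}\cong G^\flat_{\rm ad}$.
\end{prop}

\begin{proof}
Put $G_0=G\times_{G_{\rm ad}}G^\flat$. This is a central extension of $G$ by the induced torus $Z(G^\flat)$, so it is connected and $G_0(F)\to G(F)$ is surjective. The isogeny $G_{0,\rm der}\to G^\flat_{\rm der}$ is an isomorphism. Hence $G_0$ embeds in $G^\flat\times(G_0/G_{0,\rm der})$, with image containing the derived group. Lemmas \ref{products} and \ref{subgroup} give $\PP(G_0)$, and Lemma \ref{quotient} with $\omega=1$ gives $\PP(G)$.
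\end{proof}

\section{Transfer of parameters: general case}\label{general}

For the groups of Proposition \ref{list} we use the known character identities.

\begin{enumerate}
\item[(E6)] Let $G={\rm GL}_m(D)$ with $\omega$ arbitrary, or let $G$ be a unitary group with $\omega=1$. Then $SR(H)$ is spanned by the stable standard characters $\Theta_\psi$ attached to the Langlands parameters $\psi$ of $H$. The transfer of $\Theta_\psi$ is a linear combination, possibly zero, of (twisted) characters of standard modules with Langlands parameter $\eta\circ\psi$.
\end{enumerate}

For ${\rm GL}_m(D)$ this is automorphic induction; see \cite{HH,He,HI} for $D=F$ and \cite[Chs.~10--11]{HS} in general. For unitary groups see \cite{Ro}, \cite[Thms.~2.5.1, 3.2.1]{Mok} and \cite[Thm.~1.6.1]{KMSW}; the results assumed in the last two are supplied by \cite{AGIKMS,HD}. These sources treat tempered $\psi$, and the general case follows by twisting and (E3). Combining (E6) with (F1) and (F2), we obtain
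\begin{equation}\label{known}
\PP({\rm GL}_m(D),\omega)\ \text{ for all }\omega,\qquad\text{and}\qquad\PP({\rm U}_n).
\end{equation}

\begin{lemma}\label{GU}
Let $G={\rm GU}_n$ be the similitude group of the hermitian space in {\rm(b)} or {\rm(c)} of Proposition \ref{list}. Then $\PP(G,\omega)$ holds for all $\omega$.
\end{lemma}

\begin{proof}
We may assume that some $\pi\in\cS(G)$ satisfies $\pi\cong\pi\otimes\omega$, since otherwise there is nothing to prove. Then $\omega$ is trivial on $Z(G)(F)$. If $\pi$ is a subquotient of $i_M(\chi)$, then $\omega|_{M(F)}=(w\chi)\chi^{-1}$ for some $w\in W$. This character factors through the homomorphism $M(F)\to Q^\vee$ given by the commutator with $w$, so it is trivial on compact subgroups. Now ${\rm U}_n(F)$ is generated by ${\rm SU}_n(F)$ and the unitary group of the anisotropic kernel, which is a compact subgroup of $M(F)$. Hence $\omega$ is trivial on ${\rm U}_n(F)Z(G)(F)$.

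This subgroup is the image on $F$-points of the surjection ${\rm U}_n\times Z(G)\to G$, whose kernel is the torus ${\rm U}_1$. Its index in $G(F)$ is $1$ for $n=3$, and $2$ for $n=4$. Since $\PP({\rm U}_n\times Z(G))$ holds by (\ref{known}) and the proof of Lemma \ref{products}, Lemma \ref{quotient} applies unless $n=4$ and $\omega=1$.

In the remaining case the only proper standard Levi subgroup is $M$. Its adjoint group is ${\rm PGL}_1(D)$ with $D$ a quaternion algebra, so $\PP(M)$ holds by (\ref{known}) and Proposition \ref{model}. Then $\PP(G)$ follows from Proposition \ref{minimal} and the last assertion of Proposition \ref{list}.
\end{proof}

\begin{theorem}\label{thmS}
In setting {\rm(S)}, the property $\PP(G)$ holds.
\end{theorem}

\begin{proof}
Let $G$ be a counterexample of least dimension. By Propositions \ref{minimal} and \ref{list}, we have $G_{\rm ad}\cong G^\flat_{\rm ad}$, where $G^\flat$ is a product of Weil restrictions of groups ${\rm GL}_m(D)$ and of the groups in Lemma \ref{GU}. The derived group of $G^\flat$ is simply connected, and its center is an induced torus. By (\ref{known}) and Lemmas \ref{GU} and \ref{products}, the property $\PP(G^\flat,\omega)$ holds for all $\omega$. Proposition \ref{model} then gives $\PP(G)$, a contradiction.
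\end{proof}

Theorems \ref{thmT} and \ref{thmS}, together with Lemma \ref{FSsatake}, prove Theorem \ref{spectral}.

\section{Proof of Theorem \ref{main}}\label{final}

\subsection{Parts (A) and (B)}
Let $\Theta\in SR(H)_\varphi$. Since $f$ and $Z_G*f$ are left $J$-invariant, a constituent $\pi$ of $\Tran\,\Theta$ has trace zero on both unless $\pi^J\neq0$. If $\pi^J\ne0$, then $Z_G$ acts on $\pi$ by $Z(\varphi_\pi)=Z(\eta\varphi)$, by $\PP(G)$. Therefore
$$
\Theta\big((Z_G*f)^H\big)=(\Tran\,\Theta)(Z_G*f)=Z(\eta\varphi)\,\Theta(f^H)=\Theta(Z_H*f^H).
$$
By Lemma \ref{separate}, the outer terms agree for all $\Theta\in SR(H)$. By (E1), the functions $(Z_G*f)^H$ and $Z_H*f^H$ have the same stable orbital integrals. This proves (A). Part (B) is the case $Z=u$, because $u_G*f=z_u*f$ by Lemma \ref{FSsatake}.

\subsection{Part (C)}
If $f^H$ is bi-invariant under $J_H$, then $u_H*f^H=b(z_u)*f^H$, by Lemma \ref{FSsatake} for $H$. Every $z$ is of the form $z_u$, so by (B) it is enough to find a bi-invariant transfer.

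Let $f'$ be any transfer of $f$. For $H$ and each of its Levi subgroups $L'$, let $\beta$ denote the projection of virtual characters onto their Iwahori-spherical part. It commutes with induction, with unramified twists and with $W(L')$, and it preserves $\cE(L')$. By Proposition \ref{variant}, we have $\Theta(f')=0$ whenever $\Theta\in SR(H)$ and $\beta\Theta=0$. So there is a $W(L')$-invariant linear form $\ell_{L'}$ on $V_{L'}=\beta(S\cE(L'))$ such that
$$
\ell_{L'}(\beta\Theta)=(i_{L'}\Theta)(f'),\qquad\Theta\in S\cE(L').
$$

The spaces $V_{L'}\subset\cE(L')$ are graded by the characters $\zeta$ of the maximal split central torus of $L'$. For unitary $\zeta$, the space $\cE(L')_\zeta$ carries the elliptic inner product. It is positive definite, and the $\Theta_\tau$ are orthogonal for it \cite{Ar93}. The subspace $V_{L',\zeta}$ is finite-dimensional. Let ${\rm pr}$ be the orthogonal projection onto it, and extend ${\rm pr}$ to all $\zeta$ by twisting with positive characters of $L'(F)$. The resulting projection ${\rm pr}:\cE(L')\to V_{L'}$ commutes with unramified twists and with $W(L')$, and it vanishes on $\ker\beta$. In particular ${\rm pr}\,\Theta=\beta\Theta$ for $\Theta\in S\cE(L')$.

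By (\ref{decomp}) there is a unique linear form $\ell$ on $R(H)$ with
$$
\ell(i_{L'}Y)=\ell_{L'}({\rm pr}\,Y),\qquad Y\in\cE(L').
$$
It vanishes on $\ker\beta$, and $\ell(\Theta)=\Theta(f')$ for $\Theta\in SR(H)$. Given $Y\in\cE(L')$, choose $\Theta\in S\cE(L')$ with $\beta\Theta={\rm pr}\,Y$. For an unramified character $\nu$ of $L'(F)$ we have
$$
\ell\big(i_{L'}(Y\otimes\nu)\big)=\big(i_{L'}(\Theta\otimes\nu)\big)(f'),
$$
which is a regular function of $\nu$. By (\ref{decomp}) for $L'$, the same regularity holds for every $Y\in R(L')$.

The trace Paley--Wiener theorem \cite{BDK} now shows that $\ell$ is the trace against a function $f''\in C_c^\infty(H(F))$. We may project $f''$ to the Iwahori block, and so write $f''=\sum_ka_k*e*a'_k$, where $e$ is the idempotent attached to $J_H$. The function $f^H=\sum_ke*a'_k*a_k*e$ is bi-invariant under $J_H$ and has the same traces as $f''$. By (E1) it has the same stable orbital integrals as $f'$. This completes the proof of Theorem \ref{main}. \qed

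\begin{Remark}\label{limits}
The two steps in the proof of Proposition \ref{minimal} apply equally with $\cS(G)$ replaced by the set of all irreducible representations. They show that a minimal counterexample to the full $Z$-transfer conjecture gives an elliptic virtual character with no proper Jacquet modules. Supercuspidal characters have this property, and our method says nothing about them. For $\theta\ne1$ and $G$ quasi-split but ramified, the reduction to unitary principal series is still valid, and what we lack is an analogue of (E5).
\end{Remark}

\end{document}
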